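\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,top=3cm,bottom=3cm,left=2.7cm,right=2.7cm]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title[Optimal bend-and-break for foliations via jets]{Optimal bend-and-break for foliations via jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Liu--Sun--Jiang that bend-and-break holds with constant \(r+1\) for foliations of rank \(r\). The proof compares two intersection products on a space of jets along the leaves. It stays in characteristic zero and uses neither algebraicity of leaves nor stable maps. It applies to every point of every curve of negative foliated canonical degree in the regular locus of the foliation.
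\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

All varieties in this paper are defined over \(\CC\).

\subsection{Bend-and-break bounds}

Let \(X\) be a projective variety of dimension \(n\), let \(H\) be an ample divisor, and let \(C\) be a curve in the smooth locus of \(X\) with \(K_X\cdot C<0\).
Building on Mori's work~\cite{Mor79}, Miyaoka and Mori~\cite{MM86} showed that each point of \(C\) lies on a rational curve of \(H\)-degree at most \(2n\,(H\cdot C)/(-K_X\cdot C)\).
Jovinelly, Lehmann, and Riedl~\cite{JLR25} lowered \(2n\) to the optimal value \(n+1\), by breaking a family of maps at many points simultaneously.
Both proofs go through positive characteristic.

Guo and Xie~\cite{GX26} recently constructed rational curves through the points of \(C\), for smooth \(X\), without leaving characteristic zero.
They use weighted jets in the affine cone over \(X\), and they do not obtain the optimal degree bound.
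Weighted jets of smooth families also appear in work of Chen and Tseng~\cite{CT26}.

\subsection{Bend-and-break for foliations}

For a foliation \(\Ff\) of rank \(r\), one replaces \(K_X\) by \(K_\Ff\) and asks for rational curves tangent to \(\Ff\).
Work of Miyaoka~\cite{Miy87} and Shepherd-Barron~\cite{SB92} gives the constant \(2n\), and work of Bogomolov and McQuillan~\cite{BM16} gives \(2r\).
The optimal statement is due to Liu, Sun, and Jiang.

\begin{thm}[{Main theorem, \cite[Theorem~1.1]{LSJ26}}]\label{thm:main}
Let \(\Ff\) be a rank \(r\) foliation on an \(n\)-dimensional normal projective variety \(X\), and fix ample divisors \(H_1,\ldots,H_{n-1},H\).
Let \(C=D_1\cap\cdots\cap D_{n-1}\), where \(D_i\in|m_iH_i|\) is general and \(m_i\gg0\).
If \(K_\Ff\cdot C<0\), then a general point of \(C\) lies on a rational curve \(\Sigma\) which is tangent to \(\Ff\) and satisfies
\begin{equation}\label{eq:bound}
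H\cdot\Sigma\;\le\;(r+1)\,\frac{H\cdot C}{-K_\Ff\cdot C}.
\end{equation}
\end{thm}

The proof in~\cite{LSJ26} first passes to an algebraically integrable subfoliation, using the Mehta--Ramanathan theorem and~\cite{CP19}.
It then algebraizes the leaves along \(C\) as in~\cite{BM16,KST07}, reduces modulo \(p\), deforms Frobenius pullbacks, breaks them in a stack of stable maps as in~\cite{JLR25}, and lifts the result to characteristic zero.

The proof given here needs none of these steps.
It relies on the Frobenius theorem for foliations, blow-ups of smooth surfaces, and basic dimension theory and intersection theory.
Since no restriction theorem is involved, the curve need not be general, and we obtain the following stronger result.

\begin{thm}\label{thm:every}
Let \(\Ff\) be a rank \(r\) foliation on a normal projective variety \(X\), and let \(H\) be an ample divisor.
Let \(C\) be an irreducible projective curve along which \(X\) is smooth and \(\Ff\) is regular.
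If \(K_\Ff\cdot C<0\), then every point of \(C\) lies on a rational curve \(\Sigma\) which is tangent to \(\Ff\) and satisfies~\eqref{eq:bound}.
\end{thm}

\begin{rem}
The constant cannot be lowered in Theorem~\ref{thm:main}, by~\cite[Remark~1.2]{LSJ26}.
For \(\Ff=T_X\), Theorem~\ref{thm:every} gives a characteristic-zero proof of the bound of~\cite{JLR25} for normal complex varieties and ample \(H\).
\end{rem}

\subsection{Strategy of the proof}

Embed \(X\) by \(H\), and put \(h=H\cdot C\), \(\delta=-K_\Ff\cdot C\), and \(\eta_k=1+\frac12+\cdots+\frac1k\).
Suppose that all tangent rational curves through a general point of \(C\) have degree at least \(d\).
We must show that \(\delta\le(r+1)h/d\).

\smallskip\noindent\textit{Step 1: Counting rational curves.}
The tangent maps \(\PP^1\to X\) of degree \(e\) which send \(0\) to such a point depend on at most \((r+1)e/d\) parameters.

\smallskip\noindent\textit{Step 2: The jet space.}
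The \(k\)-jets along the cones over the leaves, based at points of \(C\), give a variety \(Y\to C\) of dimension \((r+1)k\).
It carries a tautological class \(\xi\), whose top self-intersection is \(-\delta\eta_k\) times its degree on a fiber \(\theta\).

\smallskip\noindent\textit{Step 3: Slicing the jet space.}
On an \(i\)-dimensional subvariety of \(Y\) dominating \(C\), the last nonzero Taylor coefficient, of order \(e\) say, makes \(\xi+(h/e)\theta\) effective.
If \(e\) is small compared with \(k\), the jets are true rational curves.
Apart from a case in which \(\xi\) is already effective, Step~1 then gives \(h/e\le(r+1)h/(di)\).
Slicing \(Y\) down to dimension zero yields
\[
\delta\,\eta_k\;\le\;\frac{(r+1)h}{d}\,\eta_{(r+1)k}+O(1),
\]
and we let \(k\to\infty\).

\smallskip
Several ideas are borrowed.
The use of jets in the affine cone, the intersection formula of Step~2 for \(\Ff=T_X\), and the observation that a jet of small degree solves the equations of \(X\) exactly are due to Guo and Xie~\cite{GX26}.
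Weighted jets and the harmonic factor go back to Green--Griffiths~\cite{GG80} and Demailly~\cite{Dem11}.
Step~1 is a form of the breaking argument of~\cite[Lemma~2.1]{JLR25}, with points counted inside a leaf as in~\cite[Lemma~6.1]{LSJ26}; we prove it by intersecting hyperplanes in the usual projective space of tuples of polynomials.
The induction in Step~3 is modeled on Zhang's inequality for successive minima~\cite[Theorem~5.2]{Zha95}.
None of these results is assumed below.

There are two new points.
Jets can be taken along a leaf whether or not it is algebraic.
Moreover, using subvarieties of \(Y\) of all dimensions, where~\cite{GX26} uses a single negative curve, produces a second harmonic sum, and comparing the two sums gives the sharp constant.

\subsection{Outline of the paper}

Section~\ref{sec:notation} writes tangency as a system of polynomial equations.
Sections~\ref{sec:curves}, \ref{sec:jets}, and~\ref{sec:slicing} contain the three steps, and Section~\ref{sec:proof} combines them.

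\subsection{Use of generative AI}

This paper, including its proofs, was produced by an AI language model.
It has not been checked by a human referee or by a proof assistant.

\section{Notation, conventions, and preliminaries}\label{sec:notation}

\subsection{Conventions}

Varieties and subvarieties are irreducible and reduced, and subvarieties are closed.
Ample divisors are Cartier or \(\QQ\)-Cartier.
Cycles have rational coefficients.
Two \(i\)-cycles on a projective variety are \emph{numerically equivalent} if they have the same degree against every product of \(i\) Cartier divisors.
From intersection theory we need only the product of a Cartier divisor with a cycle and the projection formula~\cite[Chapter~2]{Ful98}.

We use two standard facts about a smooth surface.
An ideal sheaf with finite zero set becomes invertible after finitely many blow-ups of points over that set.
A nonzero divisor supported on the exceptional curves of a sequence of point blow-ups has negative self-intersection.

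\subsection{Foliations}

\begin{defn}
A \emph{foliation} on a normal variety \(X\) is a saturated subsheaf \(\Ff\subset T_X\) stable under the Lie bracket, and \(K_\Ff=-c_1(\Ff)\).
Its \emph{regular locus} \(U\) is the open set of smooth points of \(X\) at which \(\Ff\) is a subbundle of \(T_X\).
A holomorphic map \(\varphi\) from a connected smooth curve to \(X\), with image meeting \(U\), is \emph{tangent} to \(\Ff\) if its derivative takes values in \(\Ff\) on \(\varphi^{-1}(U)\).
A curve meeting \(U\) is tangent to \(\Ff\) if its normalization map is.
\end{defn}

Since \(X\) is normal and \(T_X/\Ff\) is torsion-free, \(X\setminus U\) has codimension at least two.
By the identity theorem, tangency can be checked on any nonempty analytic open subset of \(\varphi^{-1}(U)\).

Let \(r\) be the rank of \(\Ff\).
By the Frobenius theorem, each point of \(U\) has arbitrarily small analytic neighborhoods \(\Omega\subset U\) with a submersion \(\Omega\to\CC^{\dim X-r}\) whose relative tangent bundle is \(\Ff\).
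The fibers are \(r\)-dimensional manifolds, called \emph{plaques}.
A map from a disc to \(\Omega\) is tangent to \(\Ff\) exactly when its image lies in one plaque.

\subsection{Equations for tangency}

\begin{setup}\label{setup:cone}
Let \(X\subset\PP^N\) be a normal projective variety with hyperplane class \(H\).
Let \(\Ff\) be a foliation of rank \(r\ge1\) with regular locus \(U\).
Write \([z]\in\PP^N\) for the class of \(z\in\CC^{N+1}\setminus\{0\}\).
Let \(\widehat\Ff\subset\Oo_U^{N+1}\) be the preimage of \(\Ff(-1)\) under the Euler map \(\Oo^{N+1}\to T_{\PP^N}(-1)\).
It is a subbundle of rank \(r+1\), and there is an exact sequence
\begin{equation}\label{eq:euler}
0\to\Oo_U\to\widehat\Ff(1)\to\Ff|_U\to0.
\end{equation}
\end{setup}

We keep this set-up until Section~\ref{sec:proof}.
Choose homogeneous polynomials \(g_\lambda\) generating the ideal of \(X\).
Choose also finitely many row vectors \(\omega_\mu\) of homogeneous polynomials of a common degree such that
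\begin{equation}\label{eq:kernel}
\widehat\Ff_{[z]}=\{v\in\CC^{N+1}\mid \omega_\mu(z)\,v=0\text{ for all }\mu\}\qquad\text{whenever }[z]\in U.
\end{equation}
To find them, extend the annihilator of \(\widehat\Ff\) to a coherent subsheaf of \(\Oo_X^{N+1}\).
A high twist of this subsheaf is generated by global sections, and these are given by polynomials.
Fix an integer \(c\ge1\) larger than the degrees of all the \(g_\lambda\) and \(\omega_\mu\).

Let \(\gamma\colon(\CC,0)\to\CC^{N+1}\) be a holomorphic germ with \([\gamma(0)]\in U\).
Then \([\gamma]\) maps to \(X\) and is tangent to \(\Ff\) if and only if
\begin{equation}\label{eq:tangent}
g_\lambda(\gamma)=0\quad\text{and}\quad\omega_\mu(\gamma)\,\gamma'=0\qquad\text{for all }\lambda,\mu.
\end{equation}

\section{Counting tangent rational curves}\label{sec:curves}

\begin{nota}
For \(e\ge1\), let \(M_e\) be the set of polynomial maps
\[
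\gamma(t)=a_0+a_1t+\cdots+a_et^e,\qquad a_j\in\CC^{N+1},
\]
which satisfy~\eqref{eq:tangent}, have no zero in \(\CC\), and have \(a_e\ne0\) and \([a_0]\in U\).
It is locally closed in \((\CC^{N+1})^{e+1}\).
The maps \([\gamma]\), for \(\gamma\in M_e\), are exactly the tangent morphisms \(\PP^1\to X\) of degree \(e\) which send \(0\) into \(U\).
Let \(M_e(z)\subset M_e\) be the subset where \(a_0=z\).

For an integer \(d\ge1\), let \(Z_d\) be the set of points of \(U\) lying on a tangent rational curve of degree less than \(d\).
Thus \(Z_d\) is the union of the images of the maps \(M_e\to U\), \(\gamma\mapsto[\gamma(0)]\), for \(1\le e<d\).
\end{nota}

\subsection{Limits of tangent curves}

\begin{lem}\label{lem:limit}
Let \((T,o)\) be a smooth pointed curve, and let \(s\mapsto\gamma_s\) be a morphism \(T\setminus\{o\}\to M_e\).
Let \(\beta\colon S\to T\times\PP^1\) be a sequence of point blow-ups over \(o\) such that \((s,t)\mapsto[\gamma_s(t)]\) extends to a morphism \(\Phi\colon S\to X\).
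Let \(S_o\) be the fiber of \(S\) over \(o\).
\begin{enumerate}
\item The degrees \(\Phi^*H\cdot R\) of the components \(R\) of \(S_o\) are nonnegative and have sum at most \(e\).
\item Let \(\Gamma\) be a connected union of components of \(S_o\) such that \(\Phi(\Gamma)\) is not a point, and let \(x\in\Phi(\Gamma)\cap U\).
Then \(\Gamma\) has a component \(R\) such that \(\Phi(R)\) is a tangent rational curve through \(x\).
\end{enumerate}
\end{lem}

\begin{proof}
Part~(1) holds because \(\Phi^*H\) is nef and has degree \(e\) on every fiber.

For~(2), the set \(\Phi(\Gamma)\) is connected and is not a point, so it is the union of the images of the non-contracted components of \(\Gamma\).
Choose such a component \(R\cong\PP^1\) with \(x\in\Phi(R)\).
Near a general point of \(R\), the map \(\Phi\) takes values in \(U\), and there are analytic coordinates \((u,v)\) in which \(R=\{u=0\}\) and \(S\to T\) is given by a power of \(u\).
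We have \(\partial\Phi/\partial v\in\Ff\) for \(u\ne0\), since each \([\gamma_s]\) is tangent.
By continuity the same holds for \(u=0\).
\end{proof}

\begin{lem}\label{lem:closed}
The set \(Z_d\) is Zariski closed in \(U\).
\end{lem}

\begin{proof}
Let \(1\le e<d\), and let \(x\in U\) lie in the closure of the image of \(M_e\).
By curve selection, there is a family as in Lemma~\ref{lem:limit} with \([\gamma_s(0)]\to x\) as \(s\to o\).
The strict transform of \(T\times\{0\}\) meets \(S_o\) in a point mapping to \(x\).
Lemma~\ref{lem:limit} with \(\Gamma=S_o\) gives a tangent rational curve of degree at most \(e\) through \(x\).
\end{proof}

\subsection{The dimension bound}

\begin{lem}\label{lem:dimension}
If \([z]\in U\setminus Z_d\), then \(\dim M_e(z)\le(r+1)e/d\) for every \(e\ge1\).
\end{lem}

\begin{proof}
We may assume that \(\ell:=\dim M_e(z)\ge1\).
Put \(m=\lceil\ell/(r+1)\rceil\), so that \(\ell-r(m-1)\ge m\).
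It suffices to prove \(md\le e\).

\emph{Fixing \(m\) points.}
Choose \(\gamma_*\in M_e(z)\) at which the local dimension is \(\ell\).
By Lemma~\ref{lem:closed}, there is a Frobenius neighborhood \(\Omega\subset U\setminus Z_d\) of \([z]\).
Let \(\Lambda\) be its plaque through \([z]\).
For \(\gamma\in M_e(z)\) near \(\gamma_*\) and \(t\) in a small fixed disc \(\Delta\) about \(0\), the point \([\gamma(t)]\) lies in \(\Omega\), and hence in \(\Lambda\) by tangency.

Choose distinct points \(t_1=0,t_2,\ldots,t_m\in\Delta\), and put \(x_i=[\gamma_*(t_i)]\in\Lambda\).
The condition \([\gamma(t_1)]=x_1\) holds on all of \(M_e(z)\).
Near \(\gamma_*\), each other condition \([\gamma(t_i)]=x_i\) is given by \(r\) holomorphic equations, as \(\dim\Lambda=r\).
Hence the algebraic set
\[
\{\gamma\in M_e(z)\mid[\gamma(t_i)]=x_i\text{ for }1\le i\le m\}
\]
has an irreducible component \(M\) of dimension at least \(\ell-r(m-1)\ge m\).

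\emph{Creating \(m\) base points.}
Since \(a_0=z\) is fixed, \(M\) embeds in the projective space of nonzero polynomial maps of degree at most \(e\), taken up to scalars.
Let \(\overline M\) be its closure.
For every \(\gamma\in\overline M\), the vector \(\gamma(t_i)\) lies in the line \(x_i\subset\CC^{N+1}\).
So the condition \(\gamma(t_i)=0\) is given on \(\overline M\) by a single linear equation.
As \(\overline M\) is projective of dimension at least \(m\), some point of \(\overline M\) satisfies all \(m\) of these equations.

Choose a smooth pointed curve \((T,o)\to\overline M\) which sends \(o\) to this point and \(T\setminus\{o\}\) into \(M\).
After shrinking \(T\), we can lift it to a family of nonzero polynomial maps.
Their coordinates are \(N+1\) sections of the pullback \(\Oo(e)\) of \(\Oo_{\PP^1}(e)\) to \(T\times\PP^1\).
The common zero set of these sections is a finite subset of \(\{o\}\times\PP^1\) containing every \((o,t_i)\).

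\emph{Breaking.}
Let \(\beta\colon S\to T\times\PP^1\) be a sequence of point blow-ups making the base ideal invertible.
We obtain a morphism \(\Phi\colon S\to X\) as in Lemma~\ref{lem:limit}, with
\[
\Phi^*H\sim\beta^*\Oo(e)-G
\]
for an effective exceptional divisor \(G\).
The part \(G_i\) of \(G\) over \((o,t_i)\) is nonzero, so \(\Phi^*H\cdot G_i=-G_i^2>0\).
Therefore \(\Phi\) does not contract the connected curve \(\Gamma_i=\beta^{-1}(o,t_i)\).
The strict transform of \(T\times\{t_i\}\) meets \(\Gamma_i\) and is mapped to \(x_i\), so \(x_i\in\Phi(\Gamma_i)\).

By Lemma~\ref{lem:limit}(2), some component \(R_i\) of \(\Gamma_i\) maps onto a tangent rational curve through \(x_i\).
Since \(x_i\notin Z_d\), we have \(\Phi^*H\cdot R_i\ge d\).
The \(\Gamma_i\) are disjoint, so Lemma~\ref{lem:limit}(1) gives \(md\le e\).
\end{proof}

\section{The space of jets along the leaves}\label{sec:jets}

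\begin{setup}\label{setup:curve}
Let \(f\colon B\to U\) be a nonconstant morphism from a smooth projective curve.
Put
\[
L=f^*\Oo(1),\qquad h=\deg L>0,\qquad\delta=\deg f^*\Ff.
\]
The coordinates of \(f\) form a nowhere vanishing section \(a_0\) of \(L^{\oplus(N+1)}\).
By~\eqref{eq:euler}, the subbundle \(E=f^*\widehat\Ff\otimes L\subset L^{\oplus(N+1)}\) has rank \(r+1\) and degree \(\delta\).
Fix \(k\ge1\), and put \(\rho=(r+1)k\).
Recall that \(\eta_k=\sum_{j=1}^k1/j\).
\end{setup}

\subsection{The weighted projective bundle}

Let \(\pi\colon P\to B\) be the weighted projective bundle whose fiber over \(b\) consists of the nonzero tuples
\[
(a_1,\ldots,a_k),\qquad a_j\in L_b^{\oplus(N+1)},
\]
modulo \((a_1,\ldots,a_k)\sim(\zeta a_1,\ldots,\zeta^ka_k)\) for \(\zeta\in\CC^*\).
We identify a tuple with the polynomial
\[
\gamma(t)=a_0(b)+a_1t+\cdots+a_kt^k,
\]
so that the equivalence rescales \(t\).
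All weights divide \(k!\), so \(\Oo_P(k!)\) is a \(\pi\)-ample line bundle.
Put \(\xi=c_1(\Oo_P(k!))/k!\), and let \(\theta\) be the class of a fiber of \(\pi\).
Numerically, \(\theta^2=0\).

Let \(W\subset P\) be a reduced closed subset, let \(A\) be a line bundle on \(B\), and let \(1\le j\le k\).
A \emph{function of weight \(j\) on \(W\) with values in \(A\)} is an \(A\)-valued function on the cone over \(W\) which is, locally over \(B\), a weighted homogeneous polynomial of weight \(j\).
For example, each coordinate of \(a_j\) has weight \(j\) and values in \(L\).
The \((k!/j)\)-th power of such a function is a section of \(\Oo_P(k!)\otimes\pi^*A^{k!/j}\) on \(W\).
This gives the following rule.

\begin{enumerate}
\item[\((*)\)] For a subvariety \(V\subset W\) of positive dimension, the class \(\bigl(\xi+\frac{\deg A}{j}\,\theta\bigr)\cdot V\) is numerically equivalent to a cycle supported on the zero set of the function in \(V\).
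If the function is not identically zero on \(V\), this cycle can be taken effective.
\end{enumerate}

\subsection{The intersection formula}

\begin{defn}
Let \(J\subset P\) be the closed subset defined by
\begin{equation}\label{eq:jets}
g_\lambda(\gamma)\equiv0\pmod{t^{k+1}},\qquad\omega_\mu(\gamma)\,\gamma'\equiv0\pmod{t^k}\qquad\text{for all }\lambda,\mu.
\end{equation}
These conditions are invariant under rescaling \(t\).
They do not depend on a trivialization of \(L_b\), because the \(g_\lambda\) and \(\omega_\mu\) are homogeneous.
\end{defn}

\begin{lem}\label{lem:harmonic}
There is a subvariety \(Y\subset J\) of dimension \(\rho\) which dominates \(B\).
It satisfies
\[
\xi^{\rho-1}\theta\cdot Y>0\qquad\text{and}\qquad\xi^\rho\cdot Y=-\delta\,\eta_k\;\xi^{\rho-1}\theta\cdot Y.
\]
\end{lem}

\begin{proof}
Fix \(b\in B\) and trivialize \(L_b\).
The punctured cone over a plaque through \(f(b)\) is an \((r+1)\)-dimensional submanifold of \(\CC^{N+1}\) containing \(a_0(b)\).
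Arcs in it satisfy~\eqref{eq:tangent}, so their Taylor polynomials of order \(k\) satisfy~\eqref{eq:jets}.
The Taylor polynomials of the arcs starting at \(a_0(b)\) form a manifold of dimension \((r+1)k=\rho\).
Hence every fiber of \(J\to B\) has dimension at least \(\rho-1\), and some component of \(J\) dominates \(B\) and has dimension at least \(\rho\).
Cutting it by general hyperplanes if necessary gives \(Y\).
The inequality holds because \(\xi\) is \(\pi\)-ample.

Since \(B\) is a smooth curve, there is a flag of subbundles \(0=E_0\subset E_1\subset\cdots\subset E_{r+1}=E\) with line bundle quotients.
Put \(\delta_\nu=\deg(E_\nu/E_{\nu-1})\), so that \(\sum_\nu\delta_\nu=\delta\).
For \(1\le j\le k\) and \(0\le\nu\le r+1\), consider the closed set
\[
Y_{j,\nu}=\{\gamma\in Y\mid a_1=\cdots=a_{j-1}=0,\ a_j\in E_\nu\}.
\]
If \(\gamma\in J\) and \(a_1=\cdots=a_{j-1}=0\), then the coefficient of \(t^{j-1}\) in \(\omega_\mu(\gamma)\gamma'\) is \(j\,\omega_\mu(a_0)\,a_j\).
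So \(a_j\in E\), by~\eqref{eq:jets} and~\eqref{eq:kernel}.
Our sets therefore form a chain with \(\rho\) steps:
\[
Y=Y_{1,r+1}\supset\cdots\supset Y_{1,0}=Y_{2,r+1}\supset\cdots\supset Y_{k,0}=\varnothing.
\]
On \(Y_{j,\nu}\), for \(\nu\ge1\), the class of \(a_j\) in \(E_\nu/E_{\nu-1}\) is a function of weight \(j\) with zero set \(Y_{j,\nu-1}\).
Apply \((*)\) at each step of the chain, starting from the cycle \(Y\).
We end with a zero-cycle supported on the empty set, so
\[
\prod_{j=1}^k\prod_{\nu=1}^{r+1}\Bigl(\xi+\frac{\delta_\nu}{j}\,\theta\Bigr)\cdot Y=0.
\]
Expanding with \(\theta^2=0\) gives the formula.
\end{proof}

\section{Slicing the space of jets}\label{sec:slicing}

\begin{setup}\label{setup:slicing}
In Set-up~\ref{setup:curve}, let \(d\ge1\) be an integer such that \(f(B)\not\subset Z_d\).
For \(i\ge1\), put
\[
\alpha_i=\frac{(r+1)h}{d\,i}+\frac{ch}{k}.
\]
For a \(\QQ\)-divisor class \(D\) and a subvariety \(V\subset P\), write \(D\cdot V\succeq0\) if \(D\cdot V\) is numerically equivalent to an effective cycle, possibly zero, supported on \(V\).
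\end{setup}

\begin{lem}\label{lem:effective}
In Set-up~\ref{setup:slicing}, let \(V\subset J\) be a subvariety of dimension \(i\) which dominates \(B\).
Then \((\xi+\alpha_i\theta)\cdot V\succeq0\).
\end{lem}

\begin{proof}
Since \(\theta\cdot V\succeq0\), it is enough to find \(\alpha\le\alpha_i\) with \((\xi+\alpha\theta)\cdot V\succeq0\).
Let \(e\ge1\) be the largest index such that \(a_e\) is not identically zero on \(V\).
Applying \((*)\) to a suitable coordinate of \(a_e\), we get
\begin{equation}\label{eq:leading}
\Bigl(\xi+\frac he\,\theta\Bigr)\cdot V\succeq0.
\end{equation}
We distinguish three cases.

\smallskip
\emph{Case 1: \(ce>k\).}
Then \(h/e<ch/k<\alpha_i\), and we conclude by~\eqref{eq:leading}.

\smallskip
\emph{Case 2: the polynomials \(\gamma\) having a zero in \(\CC\) are Zariski dense in \(V\).}
We show that \(\xi\cdot V\succeq0\), using the inverse of a zero as a function of weight one.
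Enlarge \(P\) by one coordinate \(u\) of weight one with values in \(\Oo_B\), and let \(\xi'\) be the tautological class of the enlarged bundle.
Let \(V'\) be the closed subset where \((a_1,\ldots,a_k)\) lies in the cone over \(V\) and
\[
a_0u^k+a_1u^{k-1}+\cdots+a_k=0.
\]
Because \(a_0\) vanishes nowhere, this equation has finitely many solutions \(u\) for each tuple, and it forces \(u=0\) when \(a_1=\cdots=a_k=0\).
Hence forgetting \(u\) defines a finite morphism \(\tau\colon V'\to V\), and \(\tau^*\xi=\xi'|_{V'}\).

A zero \(t_0\) of \(\gamma\) is nonzero, and it gives a point of \(V'\) with \(u=1/t_0\ne0\).
By density, some component \(V''\) of \(V'\) maps onto \(V\) and is not contained in \(\{u=0\}\).
Then \(\xi'\cdot V''\succeq0\) by \((*)\), and the projection formula gives \(\xi\cdot V\succeq0\).

\smallskip
\emph{Case 3: \(ce\le k\), and a general \(\gamma\in V\) has no zero in \(\CC\).}
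For \(\gamma\in V\), the polynomials \(g_\lambda(\gamma)\) and \(\omega_\mu(\gamma)\gamma'\) have degrees at most \(ce\le k\) and \(ce-1\le k-1\), respectively.
By~\eqref{eq:jets} they vanish identically, so \(\gamma\) satisfies~\eqref{eq:tangent}.

Let \(b\in B\) be the image of a general point of \(V\).
Then \(f(b)\notin Z_d\), by Lemma~\ref{lem:closed}.
Trivialize \(L_b\), and put \(z=a_0(b)\).
The fiber \(V_b\) has pure dimension \(i-1\), so the cone over it has pure dimension \(i\).
On a nonempty open subset of this cone, \(a_e\ne0\) and \(\gamma\) has no zero.
This open subset is contained in \(M_e(z)\).
Lemma~\ref{lem:dimension} gives \(i\le(r+1)e/d\), so
\[
\frac he\le\frac{(r+1)h}{d\,i}<\alpha_i,
\]
and we conclude by~\eqref{eq:leading}.
\end{proof}

\begin{lem}\label{lem:product}
In Set-up~\ref{setup:slicing}, every subvariety \(V\subset J\) of dimension \(i\) satisfies
\[
(\xi+\alpha_1\theta)\cdots(\xi+\alpha_i\theta)\cdot V\ge0.
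\]
\end{lem}

\begin{proof}
We use induction on \(i\); the case \(i=0\) is clear.
If \(V\) lies in a fiber of \(\pi\), then the product equals \(\xi^i\cdot V\), which is positive.
Otherwise \(V\) dominates \(B\).
By Lemma~\ref{lem:effective}, the class \((\xi+\alpha_i\theta)\cdot V\) is then numerically equivalent to a nonnegative combination of \((i-1)\)-dimensional subvarieties of \(J\).
The induction hypothesis applies to each of them.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Inequality~\eqref{eq:bound} is homogeneous in \(H\), so we may assume that \(H\) is very ample and that we are in Set-up~\ref{setup:cone}.
Let \(f\colon B\to C\subset U\) be the normalization.
In Set-up~\ref{setup:curve} we then have \(h=H\cdot C\) and \(\delta=-K_\Ff\cdot C>0\).
Put
\[
d=\left\lfloor\frac{(r+1)h}{\delta}\right\rfloor+1.
\]
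The theorem asserts that \(C\subset Z_d\).
Suppose that this fails.
Then we are in Set-up~\ref{setup:slicing} for every \(k\ge1\).

Let \(Y\) be as in Lemma~\ref{lem:harmonic}.
By Lemma~\ref{lem:product},
\[
0\le\prod_{i=1}^\rho(\xi+\alpha_i\theta)\cdot Y
=\Bigl(\sum_{i=1}^\rho\alpha_i-\delta\,\eta_k\Bigr)\,\xi^{\rho-1}\theta\cdot Y.
\]
The last factor is positive and \(\rho=(r+1)k\), so
\[
\delta\,\eta_k\le\sum_{i=1}^\rho\alpha_i=\frac{(r+1)h}{d}\,\eta_{(r+1)k}+(r+1)ch.
\]
The numbers \(c,d,h,\delta\) do not depend on \(k\).
Moreover \(\eta_k\to\infty\) and \(\eta_{(r+1)k}-\eta_k\le\log(r+1)\).
Dividing by \(\eta_k\) and letting \(k\to\infty\), we obtain \(d\le(r+1)h/\delta\).
This contradicts the choice of \(d\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For \(m_i\gg0\), the divisors \(m_iH_i\) are very ample.
Since \(X\setminus U\) has codimension at least two, Bertini's theorem shows that \(C\) is an irreducible curve contained in \(U\).
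Theorem~\ref{thm:every} now gives the required rational curve through every point of \(C\).
\end{proof}

\end{document}
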